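\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\val}{val}
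\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\supp}{supp}

\title[Complex structures on spin six-manifolds]
{Complex structures on all simply connected spin six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that every closed simply connected spin six-manifold carries a complex structure with vanishing first Chern class. In particular, a simply connected rational homology six-sphere is complex whenever it is almost complex, and its second homology can be any finite abelian group. From an automorphism of a rational surface preserving a cuspidal cubic, we build a threefold with prescribed homology. We deform it so that it contains rigid rational curves in prescribed classes, and reach the required diffeomorphism type by flops.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

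Is every closed almost complex six-manifold a complex manifold? This is the first case of a problem of Yau \cite[Problem~52]{Yau}. It contains the Hopf problem for $S^6$, which was answered by the construction of Claude and Alp\"oge \cite{AC}; see Engel's account \cite{Engel} and the variants in \cite{LR,Via}.

Wang \cite{Wang} adapted that construction to obtain a simply connected complex rational homology six-sphere with $H_2=\Z/2$. It realizes one of the two spin diffeomorphism types with this homology. Yang \cite{Yang} found complex rational homology six-spheres with fundamental groups $\Z/2$ and $\Z/3$. Complex structures are also known on $S^2\times S^4$ \cite{GFL} and on the connected sums of copies of $S^3\times S^3$ \cite{LuTian,ViaK3}. Each of these results concerns particular manifolds or special families. We treat the whole simply connected spin case.

\begin{theorem}\label{intro:main}
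Every closed, oriented, simply connected, smooth spin six-manifold admits a complex structure with $c_1=0$ inducing its orientation.
\end{theorem}

\begin{corollary}\label{intro:cor}
A closed simply connected smooth rational homology six-sphere admits a complex structure if and only if it is spin. Each almost complex structure on it is homotopic to an integrable one. For every finite abelian group $G$ there is such a complex threefold with $H_2\simeq H_3\simeq G$.
\end{corollary}

Both statements are proved in Section~\ref{top:section}. We do not settle Yau's problem for manifolds that are not spin or not simply connected.

The closest earlier construction is Viaclovsky's \cite{ViaK3}, which grew out of Engel's lifted translation. He closes up a family of annuli $xy=\varphi$ over a K3 surface by an automorphism $g$. He then replaces an elliptic curve by a Hopf surface, generalizing Tsuji \cite{Tsuji}, and finds $H_2=\operatorname{coker}(1-g^*)$. We take from him the family of annuli, the use of the genus of $\{\varphi=0\}$ to produce $b_3$, and the idea of extending a complex structure across the new surface without linearizing a neighborhood. Our surfaces are blow-ups of $\PP^2$ along a cuspidal cubic, in the tradition of McMullen \cite{McMullen} and Blanc \cite{Blanc}. Their Picard rank is unbounded, and we can prescribe the cokernel.

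The main new step is to pass from homology to diffeomorphism type. A flop changes the cubic form by a cube, so it suffices to have many rigid rational curves in every homology class. On the threefolds just described, a $\CC^*$-action moves the available curves in families. We show that for a suitable automorphism and a special value of the gluing parameter there is an unobstructed deformation of weight one. It breaks the action and leaves one rigid curve from each family. This deformation was suggested by Verbitsky's degenerate twistor families \cite{Verbitsky}, though we use none of his results.

Section~\ref{con:section} constructs the threefolds, and Section~\ref{main:section} states what we prove about them. Section~\ref{lat:section} chooses the automorphism, Section~\ref{hom:section} computes the topology, and Section~\ref{cur:section} produces the rigid curves. Section~\ref{top:section} performs the flops. Two facts about rational surfaces are proved in Appendix~\ref{app:surface}, and a bordism calculation is in Appendix~\ref{app:bordism}.

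\section{Construction}\label{con:section}

\subsection{The rational surface}

Let $\Delta\subset\PP^2$ be a cuspidal cubic. Identify its smooth locus with $\CC$ so that three points are collinear exactly when their sum is zero. Put $\delta=e^{\pi i/3}$, and let $\sigma$ be the projective transformation acting on $\Delta$ by multiplication by $\delta$. We call points of $\CC$ \emph{independent} if they are linearly independent over $\Q(\delta)$.

A \emph{configuration} is a finite $\sigma$-invariant set $Z\subset\CC^*$ with multiplicities $m_p\geq1$ that are constant on orbits. A point is \emph{simple} if $m_p=1$, and we assume that at least ten points are simple. Let $S$ be the blow-up of $\PP^2$ along the subschemes $m_p\,p$ of $\Delta$. We again write $\Delta$ for the strict transform. The exceptional curve $e_p$ meets $\Delta$ once and carries an $A_{m_p-1}$ point away from $\Delta$. We regard $S$ as an orbifold, so all tensor sheaves are reflexive.

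There is a two-form $\omega$ on $S$ with divisor $-\Delta$. If $h$ is the class of a line and $E_p=m_pe_p$, then
\[
 P:=\Pic S=\Z h\oplus\bigoplus\Z E_p,\qquad
 \Cl S=\Z h\oplus\bigoplus\Z e_p,\qquad e_p\cdot E_p=-1.
\]
These lattices are dual. Put $N=\Delta^\perp\subset P$. Restriction to $\Delta$ gives the period map $\per:P\to\CC$, with $\per(h)=0$ and $\per(E_p)=m_p\,p$. We denote an automorphism and its pullback operator by the same letter, and products are products of pullback operators.

We use two kinds of pairs $(f,\beta)$ in $N$, called \emph{blocks}. Every point named below belongs to $Z$ and is simple unless stated otherwise.

\smallskip\noindent
\emph{Copy blocks.} Let $(z,z';x,x')$ be independent, and put $q=-2\delta(z+z')-x-x'$. The nine points of the block are $z,\delta z,\delta^2z,z',\delta z',\delta^2z',x,x',q$. Set
\[
 f=3h-\sum_{\text{nine}}e_p,\qquad
 \beta=(e_z-e_{\delta z}+e_{\delta^2z})-(e_{z'}-e_{\delta z'}+e_{\delta^2z'}).
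\]

\noindent
\emph{Sum blocks.} Let $I$ be empty, or consist of one point of multiplicity $m>1$, together with one simple point if $m$ is odd. In the first case put $h_I=h$. In the second, choose a further point $o$ and put
\[
 h_I=h+d(h-e_o)-\sum_{p\in I}E_p,\qquad 2d=\sum_{p\in I}m_p.
\]
Let $a_1,\dots,a_4,c_1,c_2,c_3$, together with $o$ and the points of $I$, be independent. The nine points are the $a_i$, the $c_j$, and
\begin{equation}\label{con:sum}
 b=\sum a_i-\per(h_I),\qquad q=3\per(h_I)-b-\sum a_i-\sum c_j.
\end{equation}
Set $f=3h_I-\sum_{\text{nine}}e_p$ and $\beta=h_I-\sum e_{a_i}+e_b$.

\smallskip
In both cases $f^2=f\cdot\beta=0$. Also $\per(f)=\per(\beta)=0$, because $1-\delta+\delta^2=0$ and by \eqref{con:sum}.

\begin{lemma}\label{con:block}
Each block gives an automorphism $T$ of $S$, its \emph{transvection}, with
\begin{equation}\label{con:eichler}
 Ty=y+(y\cdot f)\beta-(y\cdot\beta)f-\tfrac12\beta^2(y\cdot f)f.
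\end{equation}
It fixes $\Delta$ pointwise, acts trivially on $\cO(\Delta)|_\Delta$, and preserves $\omega$. It is already defined on the blow-up at the points named in the block, and it preserves every other $e_p$. It varies holomorphically under small changes of the points that keep the defining linear relations.

For a copy block, $|f|$ is an elliptic pencil. The members not containing $\Delta$ are irreducible and avoid $\Delta\cup\Sing S$, and one of them is nodal.
\end{lemma}

The proof is in Appendix~\ref{app:surface}.

\subsection{The quotient threefold}

Let $g$ be a product of $\sigma$ and transvections. Let $L_0,\dots,L_r$ be integral combinations of the $e_p$, and put $L=\sum L_j$. We call these data \emph{admissible} if the following hold.
\begin{enumerate}[label=(A\arabic*)]
\item $gL_j\sim L_j+C_j$, where $C_0,\dots,C_r$ are distinct irreducible curves, with at worst nodes, that avoid $\Delta\cup\Sing S$.
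\item $L\cdot\Delta=0$, the class $L$ takes the value $1$ on $N$, and $L\cdot E_p=1$ whenever $m_p>1$.
\end{enumerate}
Let $\LL$ be the orbifold line bundle $\cO(L)$, with a Hermitian metric. By (A2), $L$ generates each local class group, so the complement $\LL^\times$ of the zero section is smooth. Choose $\Phi:\LL\to g^*\LL$ with divisor $\sum C_j$. Choose $\lambda\in\CC^*$ such that $\Psi=\lambda\Phi$ has norm less than one everywhere. We also view $\Psi$ as a self-map of $\LL$ covering $g$.

Consider the hypersurface $xy=\Psi$ in $g^*\LL\oplus\LL^{-1}$. Order the two branches at each node of each $C_j$. Locally $\Psi=s_1\cdots s_k$, where the $s_i$ define the smooth branches, listed in increasing order of $j$. The charts
\begin{equation}\label{con:charts}
 x_iy_i=s_i,\qquad x_iy_{i+1}=1,\qquad x=x_k,\quad y=y_1
\end{equation}
define a proper small resolution $Y$ of the hypersurface. Write $\pr:Y\to S$ for the projection.

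The region $\cA=\{|x|\leq1,\ |y|\leq1\}\subset Y$ is compact. Its outer boundary $|x|=1$ and inner boundary $|y|=1$ are disjoint. Identify a point near the outer boundary over $z$ with the point over $g(z)$ for which $1/y=x$. This biholomorphism of collars exchanges inside and outside, so it produces a compact complex threefold $V$. For one smooth curve on a smooth surface, this is the construction of \cite[Section~2]{ViaK3}.

The circle acts on $V$ with weights $(1,-1)$ on $(x,y)$. By \eqref{con:charts}, its fixed set is the disjoint union of the normalizations $\widetilde C_j$. The image of the boundary of $\cA$ is the unit circle bundle of $\LL$. More generally,
\begin{equation}\label{con:collar}
 \{v\in\LL:\ \rho^{-1}\leq|v|\leq\rho\}\ \text{ embeds in }V
 \quad\text{if }\sup|\Psi|<\rho^{-2}.
\end{equation}
Let $D\subset V$ be the divisor over $\Delta$, and put $U=V\setminus D$.

\subsection{The logarithmic transformation}

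Let $\Sigma$ be the boundary of a regular neighborhood of $\Delta$ in $S$. It is a rational homology sphere, since $\Delta$ is homeomorphic to $S^2$ and $\Delta^2<0$.

\begin{proposition}\label{con:log}
There is a closed smooth manifold $X=U\cup\cH$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cH$ has a neighborhood $\Sigma\times S^1\times D^2$. Its boundary meets the hypersurface $|y|=1$ transversely in $\Sigma\times S^1\times\{1\}$.
\item The circle action extends smoothly to $X$, without fixed points on $\cH$.
\item There is an integer $\nu$, independent of $g$, $\lambda$ and small changes of $Z$, as follows. Put $\Theta=T_V(-\nu D)$. For every small integrable Beltrami form $\varphi\in A^{0,1}(V,\Theta)$, the complex structure that $\varphi$ defines on $U$ extends to a complex structure on $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Blow up the cusp with weights $(2,3)$ and contract the strict transform of $\Delta$. We obtain an orbifold $S'$ containing a rational curve $B$ with three orbifold points, and $S'\setminus B=S\setminus\Delta$. Let $\cN$ be the orbifold normal bundle of $B$. Then $\cN^\times$ is a manifold, and its unit circle bundle is $\Sigma$.

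On the weighted tangent cone at the cusp, transvections act trivially and $\sigma$ acts by a root of unity. So $g$ acts on $\cN$ by a scalar $e^{2\pi ia}$ with $0\leq a<1$. Since $L\cdot\Delta=0$, the bundle $\LL$ descends to $S'$ and is trivial on $B$. There $\Psi$ is a scalar $e^{2\pi i\tau_0}$ with $\operatorname{Im}\tau_0>0$. Repeating the quotient construction over $S'$ compactifies $U$ by a smooth orbifold divisor $D'$, whose punctured normal bundle is
\[
 U_0=(\cN^\times\times\CC)\big/\bigl\langle (n,\tau)\mapsto(n,\tau+1),\
 (n,\tau)\mapsto(e^{2\pi ia}n,\tau+\tau_0)\bigr\rangle.
\]
Give $U_0$ a cylindrical metric, invariant under scaling $n$ and translating $\tau$.

Choose an equivariant smooth retraction of a neighborhood onto $D'$. Choose also an equivariant smooth isomorphism from $\cO(D')$ to the pulled-back normal bundle, equal to the identity on $D'$. The canonical section of $\cO(D')$ then identifies the end of $U$ with the end $|n|\to0$ of $U_0$. Locally, $n$ is a holomorphic defining function times a smooth unit. This unit and the pulled-back coordinates of $D'$ are holomorphic along $D'$. Hence the two complex structures satisfy
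\begin{equation}\label{con:decay}
 \nabla^j(J-J_0)=O(|n|),\qquad 0\leq j\leq7,
\end{equation}
in the cylindrical metric.

The passage from $S$ to $S'$ is birational. Therefore seven derivatives of a smooth tensor on $V$, measured in the cylindrical metric, grow at most like a fixed negative power of the equation of $D$. That equation is bounded by a positive power of $|n|$. So for $\nu$ large, \eqref{con:decay} also holds for the structure defined by $\varphi$.

Now put
\[
 z=e^{2\pi i\tau/\tau_0},\qquad w=e^{-2\pi i(a+10)\tau/\tau_0}\,n.
\]
Both are invariant under the second generator, and the first multiplies them by constants. Thus $U_0=(\cN^\times\times\CC^*)/\Z$, where $w$ is multiplied by a scalar $c$ with $|c|\neq1$. Moreover $|n|=|w||z|^{a+10}$. Adding the divisor $z=0$ fills the end with $\cH=\cN^\times/c^{\Z}\cong\Sigma\times S^1$, and this defines $X$.

The meridian of $\cH$ is the path $\tau\mapsto\tau+s\tau_0$, $0\leq s\leq1$, with $w$ constant. After an isotopy, the hypersurface $|y|=1$ is $\operatorname{Im}\tau=0$ on the end, and the meridian crosses it once. This proves (i). The circle acts by $\tau\mapsto\tau+s$, which proves (ii).

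The frame $\partial_w,z\partial_z$ is invariant. So \eqref{con:decay} shows that in the coordinates $(w,z)$, the tensor $J-J_0$ and its derivatives through order seven are $O(|z|^2)$. Thus $J$ extends to a $C^7$ almost complex structure on $X$, integrable by continuity. The Newlander--Nirenberg theorem \cite{NN} gives a holomorphic atlas that is $C^1$-compatible with the smooth structure. Its underlying smooth manifold is therefore diffeomorphic to $X$.
\end{proof}

\section{Main result}\label{main:section}

A \emph{$(-1,-1)$-curve} is a smooth rational curve with normal bundle $\cO(-1)^{\oplus2}$.

\begin{theorem}\label{main:theorem}
Let $G$ be a finite abelian group, let $r,\gamma\geq0$, and put $\Lambda=G\oplus\Z^r$. There are a cubic form $\mu$ and a linear form $\wp$ on $\Hom(\Lambda,\Q)$ with the following property. For every finite list $(\alpha_i)$ in $\Lambda$, repetitions allowed, there are a compact simply connected complex threefold $X$ and an isomorphism $H_2(X;\Z)\simeq\Lambda$ such that:
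\begin{enumerate}[label=\textup{(\roman*)}]
\item $c_1(X)=0$ and $b_3(X)=2\gamma$;
\item the cup form and $p_1(X)$ on $H^2(X;\Q)$ are $\mu$ and $\wp$;
\item $X$ contains pairwise disjoint $(-1,-1)$-curves of classes $\alpha_i$.
\end{enumerate}
\end{theorem}

The proof is completed at the end of Section~\ref{cur:section}. For rational homology spheres one takes $r=\gamma=0$, and (ii) is then empty.

\section{The action on the Picard lattice}\label{lat:section}

\subsection{Complete words}

Consider a word $g=B_t\cdots B_1$ in which one letter is $\sigma$ and the others act by formulas of the form \eqref{con:eichler}. We call it \emph{complete} if the vectors $f,\beta$ of those letters form a basis of $N/(\sigma-1)P$.

\begin{lemma}\label{lat:coker}
If $g$ is complete, then $N/(g-1)P\simeq\bigoplus_O\Z/m_O$, where $O$ runs over the $\sigma$-orbits in $Z$.
\end{lemma}

\begin{proof}
Put $N_j=(\sigma-1)P$ or $\Z f+\Z\beta$, according to the letter $B_j$. Then $N=\bigoplus N_j$ and $(B_j-1)P\subset N_j$. The components of $(g-1)y$ satisfy $y_j=(B_j-1)(y+y_1+\dots+y_{j-1})$. Hence $g-1$ differs from $\sum(B_j-1)$ by a unitriangular automorphism of $N$.

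The map $\sigma-1$ is onto its summand, with kernel $P^\sigma$. By \eqref{con:eichler}, the coordinates of $(T-1)y$ are a unimodular transform of $(y\cdot f,y\cdot\beta)$. So the cokernel is that of
\[
 P^\sigma\longrightarrow\Hom(N/(\sigma-1)P,\Z)=(\Cl S)^\sigma/\Z\Delta.
\]
Since $\Delta\in P^\sigma$, it equals $(\Cl S)^\sigma/P^\sigma$.
\end{proof}

An \emph{extension} of a complete word adds two orbits to $Z$ and inserts one letter $T$. We require that the sums of the coefficients of $f$ and $\beta$ over the two new orbits form a unimodular matrix. The new word $g'$ is again complete. A $\sigma$-invariant class in $\Cl S$ extends uniquely, by adding multiples of the two new orbit sums $\sum e_p$, to a $\sigma$-invariant class orthogonal to $f$ and $\beta$.

\begin{lemma}\label{lat:extension}
If both new orbits are simple, the inclusion $P\subset P'$ induces an isomorphism $P/(g-1)P\simeq P'/(g'-1)P'$. If moreover $g'=Tg$, then in this group $f=\beta=0$, and $e_p=e_{\delta p}$ on the new orbits.
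\end{lemma}

\begin{proof}
Write $g=g_1g_2$ and $g'=g_1Tg_2$, so that $g'-1=(g-1)+g_1(T-1)g_2$. The two new orbit sums are fixed by $g_1$ and $g_2$. Applying $g'-1$ to them shows that
\[
 (g'-1)P'=(g-1)P'+\Z g_1f+\Z g_1\beta.
\]
Now $P'/(g-1)P'=P/(g-1)P\oplus\Z^2$, and $g_1f,g_1\beta$ project to a basis of $\Z^2$.
\end{proof}

\subsection{The choice of the automorphism}

\begin{proposition}\label{lat:choice}
Given $G,r,\gamma$ and a finite list $(\alpha_i)$ in $G\oplus\Z^r$, there are admissible data with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $g=A\sigma$ is complete, and $N/(g-1)P\simeq G$. The $L_j$ are $\sigma$-invariant.
\item $C_0$ has geometric genus $\gamma$, and the other $C_j$ are rational. The numbers $L_i\cdot C_j$ and $C_i\cdot C_j$ depend only on $r$ and $\gamma$.
\item There are independent simple points $x_1,x_2,x_3$ whose orbits have coefficient zero in every $L_j$.
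\item There are curves $\Gamma_i$, each the strict transform of a line through three simple points. These points lie outside the orbits in \textup{(iii)} and have coefficient zero in $L$. Moreover
\[
 \bigl([\Gamma_i],L_1\cdot\Gamma_i,\dots,L_r\cdot\Gamma_i\bigr)=\alpha_i.
\]
\item The admissible data deform holomorphically with small parameters $\varepsilon=(\varepsilon_i)$, so that the class $\Gamma_i$ has period $\varepsilon_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Begin with the word $\sigma$ and the orbits of four independent simple points $x_1,\dots,x_4$. Every new letter is placed on the left. To \emph{copy} a simple point $z$ independent of $x_1,x_2$, choose $z'$ independent of all earlier points. Then add the copy block $(z,z';x_1,x_2)$ and the orbits of $z'$ and $q$. Modulo $(\sigma-1)P$, its vector $\beta$ is $e_z-e_{z'}$, and $f$ eliminates $e_q$.

All points will be linear forms over $\Q(\delta)$ in the freely chosen ones. The defining formulas show that forms representing different orbits are nonzero and not proportional, so the orbits are distinct. Each time a copy is used as an input to a sum block, a new one is made.

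\smallskip\noindent
\emph{Step 1: a complete word.} Add the copy blocks $(x_1,x_2;x_3,x_4)$ and $(x_2,x_3;x_1,x_4)$, with the orbits of their points $q$. Make eight copies $a_i,c_j,b$ of $x_3$ and one copy $q$ of $x_4$. Specialize the positions of $b$ and $q$ so that \eqref{con:sum} holds with $I=\emptyset$, and add this sum block. The copy blocks remain valid.

Work modulo $(\sigma-1)P$. The first two blocks identify $e_{x_1},e_{x_2},e_{x_3}$ with a single class $e$. The last block gives $h=3e$ and then $e_{x_4}=e$. Each relation eliminates one generator with coefficient $\pm1$, and only $e$ remains. So the word is complete.

\smallskip\noindent
\emph{Step 2: the curves $C_j$.} Make copies $z_0,z_*,z_1,\dots,z_r$ of $x_3$, in this order, with transvections $T_0,T_*,T_1,\dots,T_r$. Put $k=\lfloor\gamma/2\rfloor$. Let $L_j$ be the $\sigma$-invariant combination of the new $e_p$ that is orthogonal to all vectors $f,\beta$, except that
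\[
 L_j\cdot\beta_j=-1,\qquad L_0\cdot\beta_*=-k.
\]
In particular, $L_i\cdot e_{z_j}=\delta_{ij}$ and $L_i\cdot e_{q_j}=-3\delta_{ij}$ for $0\leq i,j\leq r$. So $L$ takes the value $1$ on $e_{z_0}-e_{x_3}\in N$. By \eqref{con:eichler},
\[
 gL_0-L_0=T_r\cdots T_1(T_*f_0+kf_*),\qquad
 gL_j-L_j=T_r\cdots T_{j+1}f_j\quad(j\geq1).
\]
For $j\geq1$, let $C_j$ be a nodal member of this pencil. Since $T_*f_0\cdot f_*=f_0\cdot f_*=4$, Lemma~\ref{app:genus} gives a curve $C_0$ of geometric genus $\gamma$ in the first class. The matrix $(C_j\cdot e_{q_i})$ is unitriangular. Hence the $C_j$ are distinct, and
\begin{equation}\label{lat:onto}
 P\longrightarrow\Z^{r+1},\qquad y\longmapsto(C_j\cdot y)_j\quad\text{is surjective.}
\end{equation}

All later steps are extensions. We extend each $L_j$ as above and replace $C_j$ by its pullback under the new transvection. This preserves (A1), (ii), (iii) and \eqref{lat:onto}.

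\smallskip\noindent
\emph{Step 3: torsion.} Write $G=\bigoplus\Z/m_i$. For each $m_i$, add a sum block in which $I$ contains a new point $p$ of multiplicity $m_i$. Take $b$ to be a copy of $z_0$, and take the $a_i$, the $c_j$, the point $o$ and any simple point of $I$ to be copies of $x_3$. Solve \eqref{con:sum} for the new points $p$ and $q$. The equation $L\cdot\beta=0$ gives $L\cdot E_p=1$.

By Lemma~\ref{lat:coker}, $N/(g-1)P\simeq G$. All later orbits are simple, so Lemma~\ref{lat:extension} lets us keep this identification.

\smallskip\noindent
\emph{Step 4: points of arbitrary class.} For $y\in N$ put
\[
 \val(y)=\bigl([y],L_0\cdot y,\dots,L_r\cdot y\bigr)\in G\oplus\Z^{r+1}.
\]
This map is onto, by \eqref{lat:onto} and the identity $L_j\cdot(g-1)y=-C_j\cdot gy$. Let $e$ now be the exceptional curve over a new copy of $x_3$, and put $\kappa=\val(3e-h)$. This element has finite order.

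Let $\cS$ be the set of values $\val(e_p-e)$, where $p$ is a point $z'$ or $b$ that can be created by further extensions with simple orbits. By Lemma~\ref{lat:extension}, copying such a point preserves its value. The same lemma shows that in a sum block with new points $b,q$, the class $e_b$ can be replaced by $\sum e_{a_i}-h_I$.

Thus $0\in\cS$, and $\cS$ is closed under $(s_1,\dots,s_4)\mapsto\sum s_i+\kappa$. It therefore contains all positive multiples of $\kappa$, hence $-\kappa$, and so it is closed under addition. Taking for $a_1$ an existing simple point $p$ shows that $\val(e_p-e)\in\cS$. Taking $p\in I$ shows that $\val(E_p-m_pe)\in\cS$. These classes and $3e-h$ generate $N$, so $\cS$ generates $G\oplus\Z^{r+1}$ as a group.

The points $z_j$ and $q_j$ show that the monoid $\cS$ projects onto $\Z^{r+1}$. Since $G$ is finite, $\cS$ is a group. Hence $\cS=G\oplus\Z^{r+1}$.

\smallskip\noindent
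\emph{Step 5: the lines.} Regard $\alpha_i$ as an element of $G\oplus\Z^{r+1}$ whose integer coordinates have sum zero. Make two copies $a,a'$ of $x_3$, and a copy $a''$ of a point of value $-\kappa-\alpha_i$. Specialize its position to $a''=-a-a'-\varepsilon_i$. Its copy block remains valid. The class $\Gamma_i=h-e_a-e_{a'}-e_{a''}$ has value $\alpha_i$ and period $\varepsilon_i$. At $\varepsilon=0$ it is the strict transform of a line. This gives (iv) and (v).

Finally, $L\cdot\Delta$ is a multiple of six. Add a sum block with $I=\emptyset$, with $a_1=z_0$ or $a_1=q_0$, and with copies of $x_3$ as its other inputs. This changes $L\cdot\Delta$ by $6$ or by $-18$, respectively. Repeating these two operations makes $L\cdot\Delta=0$.
\end{proof}

\section{The fundamental group and the integral homology}\label{hom:section}

\begin{proposition}\label{hom:main}
For admissible data, $X$ is simply connected, $c_1(X)=0$, and its Euler characteristic is $\sum\chi(\widetilde C_j)$. Moreover,
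\[
 H_2(X;\Z)\simeq N/(g-1)P\ \oplus\ \Z^r.
\]
A cycle in the collar \eqref{con:collar} lying over $\Gamma\in N$ has class $([\Gamma],L_1\cdot\Gamma,\dots,L_r\cdot\Gamma)$. If $N/(g-1)P$ is finite, the rational cup form and $p_1(X)$ depend only on the numbers $L_i\cdot C_j$, $C_i\cdot C_j$ and the genera of the $C_j$.
\end{proposition}

\begin{proof}
The curves in $X$ over $\Sing S$ have real codimension four. We may remove them when computing $\pi_1$ and $H_2$.

Let $S^\circ$ be $S$ minus $\Sing S$ and an open regular neighborhood of $\Delta$. The group $\pi_1(\PP^2\setminus\Delta)$ is cyclic and generated by a meridian. This meridian bounds a disc in a simple $e_p$, so $S^\circ$ is simply connected. The complement of $S^\circ$ in the minimal resolution retracts to a disjoint union of simply connected curves. The exact sequences of the pairs give
\[
 H_2(S^\circ)=N,\qquad H_2(S^\circ,\Sigma)=P/\Z\Delta.
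\]
Let $Q$ be the unit circle bundle of $\LL$ over $S^\circ$. By (A2) and the Gysin sequence, $Q$ is simply connected and $H_2(Q)=N\cap L^\perp$. Also $H_2(Q,\partial Q)$ maps onto $P/\Z\Delta$.

Put $Y^\circ=\pr^{-1}(S^\circ)$. The zero divisor of $x$ is reduced, with one irreducible component $Y_j$ over each $C_j$. Its complement is $g^*\LL^\times$. Hence $Y^\circ$ is simply connected, and there is an exact sequence
\[
 N\cap(gL)^\perp\longrightarrow H_2(Y^\circ)\longrightarrow\Z^{r+1}\longrightarrow0,
\]
whose second map is intersection with the $Y_j$. Since $\sum Y_j\sim\pr^*gL$, the map
\[
 H_2(Y^\circ)\longrightarrow N\oplus\Z^r,\qquad
 \xi\longmapsto(\pr_*\xi,\ Y_1\cdot\xi,\dots,Y_r\cdot\xi)
\]
is an isomorphism.

By Proposition~\ref{con:log}(i), removing a thickening $Q\times(0,1)$ of the gluing hypersurface leaves a space homotopy equivalent to $Y^\circ$. The boundary of $Q\times[0,1]$ is connected, so van Kampen gives $\pi_1(X)=1$. We also obtain an exact sequence
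\[
 H_2(Q,\partial Q)\longrightarrow H_2(Y^\circ)\longrightarrow H_2(X)\longrightarrow0.
\]
The first map takes a relative cycle to its inner copy minus its outer copy, closed up over $\Sigma$. Suppose that the cycle lies over $c\in P$. The inner copy lies over $c$ and has intersection number $C_j\cdot c$ with $Y_j$. The outer copy lies over $gc$ and misses $Y_j$. The projection of the closed cycle to $S$ equals $c-gc$ modulo $\Z\Delta$. It equals $c-gc$ exactly, since both classes are orthogonal to $\Delta$. Thus
\[
 H_2(X)=(N\oplus\Z^r)\big/\bigl\{(c-gc,\ C_1\cdot c,\dots,C_r\cdot c):c\in P\bigr\}.
\]
By (A1), $gL_j\cdot(c-gc)=C_j\cdot c$. So the map $(a,n)\mapsto\bigl([a],(gL_j\cdot a-n_j)_j\bigr)$ is the required isomorphism. A cycle over $\Gamma$ at the inner boundary has $n_j=C_j\cdot\Gamma$, which gives its class.

The form $\omega\wedge dx/x$ extends to a nowhere vanishing three-form on $Y^\circ$. Since $H_2(Y^\circ)\to H_2(X)$ is onto, $c_1(X)=0$. The Euler characteristic of $X$ is that of the fixed set of the circle.

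For the last assertion, the $j$th coordinate of $\Z^r$ is the Chern class of the $\Q$-line bundle $\pr^*(gL_j)\otimes\cO(-Y_j)$. This bundle restricts to $L_j$ at the inner boundary and to $gL_j$ at the outer boundary. It therefore descends equivariantly to $U$. Its equivariant class extends to $X$, because
\[
 H^2_{S^1}(\Sigma\times S^1\times\partial D^2;\Q)=H^2(\Sigma\times S^1;\Q)=0.
\]
By \eqref{con:charts}, its weight and degree on each $\widetilde C_i$ are determined by the stated intersection numbers and the numbers of nodes. The same holds for the two normal line bundles of $\widetilde C_i$. The numbers of nodes are determined by adjunction. The localization formula \cite{AB} now computes the cup form and $p_1$ from these data.
\end{proof}

\section{Rigid rational curves}\label{cur:section}

\subsection{Vector fields of positive weight}

A tensor has \emph{weight $l$} if pulling it back by $c\in S^1$ multiplies it by $c^l$. Let $\cT_l$ be the orbifold bundle on $S$ of weight-$l$ vector fields on $\LL^\times$ that vanish to order $\nu$ over $\Delta$. Contraction with $\omega$ identifies $T_S$ with $\Omega^1(\Delta)$, so there is an exact sequence
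\begin{equation}\label{cur:atiyah}
 0\longrightarrow\cO(-lL-\nu\Delta)\longrightarrow\cT_l\longrightarrow
 \Omega^1(-lL-(\nu-1)\Delta)\longrightarrow0.
\end{equation}

\begin{lemma}\label{cur:sequence}
For $l\geq1$, pullback by $\Psi$ is holomorphic on $\cT_l$ and is compatible with \eqref{cur:atiyah}. The weight-$l$ cohomology of $\Theta$ fits into an exact sequence
\[
 \cdots\to H^i(V,\Theta)_l\to H^i(S,\cT_l)\xrightarrow{\,1-\Psi^*\,}H^i(S,\cT_l)\to H^{i+1}(V,\Theta)_l\to\cdots,
\]
where the map $H^i(V,\Theta)_l\to H^i(S,\cT_l)$ is restriction to the collar.
\end{lemma}

\begin{proof}
Take a chart $x_iy_i=s_i$, and let $(s_i,z)$ be coordinates on $S$. The fields of weight $l\geq1$ have the $\cO_S$-basis $x_i^{l+1}\partial_{x_i}$, $x_i^{l-1}\partial_{y_i}$, $x_i^l\partial_z$. In the coordinates $(x_i,s_i,z)$ on $\{x_i\neq0\}$ these become
\[
 x_i^l(x_i\partial_{x_i}+s_i\partial_{s_i}),\qquad x_i^l\partial_{s_i},\qquad x_i^l\partial_z,
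\]
which again form a basis. So each weight-$l$ field on $\{x\neq0\}$ extends uniquely over $Y$. Its restriction to $\{y\neq0\}$ is its pullback by $\Psi$. Compatibility with \eqref{cur:atiyah} holds off $\bigcup C_j$, hence everywhere.

Weight-$l$ cohomology is the cohomology of the sheaf of weight-$l$ fields on the orbit space. The map $\cA/S^1\to S$ is proper, and its fibers are intervals. On each interval the sheaf is locally constant away from the fixed points. We have just seen that the stalk at a fixed point maps isomorphically to the stalks on its outer side. By proper base change, restriction from $\cA$ to its outer boundary is an isomorphism on weight-$l$ cohomology. The Mayer--Vietoris sequence for the identification of the two boundaries is then the stated sequence.
\end{proof}

We therefore look for $g$ such that $\Phi^*$ has an eigenvalue on $H^1(S,\cT_1)$ much larger than $\sup|\Phi|$.

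\subsection{A resonant automorphism}

Let $S_0$, $A$ and the $\Gamma_i$ be given by Proposition~\ref{lat:choice}, with $\varepsilon=0$. Fix
\[
 k>\max\bigl\{1,\ \dim H^1(S_0,\Omega^1(-L))\bigr\}.
\]
Copy $x_3$ a further $k+2$ times, and call the resulting surface $S$. Denote the new transvections by $R_1,\dots,R_k,R,R'$. Each $L_j$ extends with coefficient zero on the new points. The new transvections and $\sigma$ preserve the divisors $L_j$, so they lift naturally to $\LL$. Put $\cG=\langle R_1,\dots,R_k\rangle$ and $A_0=R_k\cdots R_1\sigma$.

For $u,u'\in\cG$ and $n\geq0$, define
\begin{equation}\label{cur:word}
 g_n=(u'^nR'u'^{-n})\,A\,(u^nRu^{-n})\,A_0.
\end{equation}
Conjugation by $\cG$ does not change the coefficients of the blocks of $R$ and $R'$ on their new orbits. So $g_n$ arises from $A\sigma$ by extensions with simple orbits. It gives admissible data, with each $C_j$ replaced by its pullback under the first factor. By Lemma~\ref{lat:extension}, the group $G$ and the classes of the $\Gamma_i$ are unchanged. So are the numbers in Proposition~\ref{lat:choice}(ii). Let $\Phi_n$ be the composite of the natural lifts with one fixed map $\LL\to A^*\LL$ whose divisor is $\sum C_j$.

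\begin{lemma}\label{cur:unipotent}
Let $u\in\cG$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $F\leq F'$ be Weil divisors supported on $\Delta\cup\supp L$. Then $u$ acts unipotently on the kernel and cokernel of $H^i(\Omega^1(F))\to H^i(\Omega^1(F'))$, and of $H^i(\cO(F))\to H^i(\cO(F'))$.
\item The lifts of $u^{\pm n}$ to $\LL$ have norm $e^{o(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{con:block}, $du$ is unipotent along $\Delta$. For $e_p\subset\supp L$, the restriction of $u$ to $e_p\simeq\PP^1$ therefore has derivative one at the fixed point $e_p\cap\Delta$. So it is a unipotent M\"obius transformation.

For (i), we may assume that $F'-F$ is a single curve. The quotient sheaf is then a vector bundle on that curve. If the curve is $\Delta$, then $u$ acts unipotently on the bundle itself. If it is $e_p$, then $u$ acts unipotently on the fiber at $e_p\cap\Delta$. The Harder--Narasimhan pieces are then of the form $\cO(d)\otimes W$, with unipotent action on both factors. In either case the action on cohomology is unipotent.

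For (ii), let $c$ be the logarithm of the pointwise norm of the lift of $u$. It is a continuous function on $S$. Its Birkhoff averages tend uniformly to zero if $c$ has integral zero for every ergodic invariant probability measure. Off $\supp L$ we have $c=\log|s_L|-\log|s_L|\circ u$ up to sign, where $s_L$ is the canonical rational section. A bounded coboundary of a finite measurable function has integral zero, which settles measures giving no mass to $\supp L$.

An ergodic measure on $e_p$ is a point mass at a fixed point. That point is $e_p\cap\Delta$, unless $u$ is the identity on $e_p$. In the latter case $c$ is constant on $e_p$. Since $c$ vanishes at $e_p\cap\Delta$, the integral is zero in both cases.
\end{proof}

The $R_i$ are parabolic isometries of the Lorentzian lattice $P$, with distinct fixed isotropic vectors $f_i$. So $u_0=R_1^aR_2^a$ is hyperbolic for large $a$. On $H^1(S,\Omega^1)=P\otimes\CC$ it has simple real eigenvalues $\theta^{\pm1}$ with $\theta>1$, and its other eigenvalues have modulus one. The eigenvectors for $\theta^{\pm1}$ are isotropic and are not proportional to integral vectors.

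By Lemma~\ref{cur:unipotent} and \eqref{cur:atiyah}, the same description of the eigenvalues holds on each $H^1(S,\cT_l)$ and on the Serre dual spaces
\[
 W=H^1(S,\Omega^1(-L)),\qquad W^\vee=H^1(S,\Omega^1(L)).
\]
On $H^0(S,\cT_l)$ and $H^2(S,\cT_l)$, all eigenvalues equal one.

Let $u$ be conjugate to $u_0$ in $\cG$. Write $\eta\in W$, $\eta^\vee\in W^\vee$ and $\bar\eta\in P\otimes\CC$ for its $\theta$-eigenvectors. If $F$ is a large $\sigma$-invariant effective divisor on $\supp L$, all three come from the $\theta$-eigenvector in $H^1(\Omega^1(-F))$. The comparison maps commute with $\cG$, $R$, $R'$ and $\sigma$. Two consequences follow.
\begin{enumerate}[label=(\alph*)]
\item Up to nonzero constants, a pairing between translates of such eigenvectors under these automorphisms can be computed in $P\otimes\CC$. Indeed, $\langle\eta^\vee,\cdot\rangle$ and $\bar\eta\cdot(\cdot)$ pull back to eigenfunctionals for the same simple eigenvalue.
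\item The integral of such a translate over a curve disjoint from $\supp L$ can also be computed in $P\otimes\CC$. Here $\LL$ is trivialized along the curve by $s_L$.
\end{enumerate}
The operator $A$ acts on $W$ through $\Phi$, and (a) does not apply to it.

\begin{lemma}\label{cur:nonzero}
There are conjugates $u,u'$ of $u_0$ in $\cG$ whose eigenvectors satisfy
\[
 \langle\eta'^\vee,A\eta\rangle\neq0,\qquad\langle\eta^\vee,A_0\eta'\rangle\neq0.
\]
\end{lemma}

\begin{proof}
Write $\eta=\rho\eta_0$ and $\eta'=\rho'\eta_0$ with $\rho,\rho'\in\cG$, and likewise for the dual vectors. Both pairings are polynomial in $(\rho,\rho')$. The group $\cG$ is generated by unipotent operators, so its Zariski closure is irreducible. It suffices to show that neither pairing vanishes identically.

By (a), the second is a multiple of the product of the isotropic vectors $\rho\bar\eta_0$ and $A_0\rho'\bar\eta_0$. It vanishes only if they are proportional. This is not always so, since \eqref{con:eichler} gives
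\begin{equation}\label{cur:square}
 (R_i-1)^2\bar\eta_0=-\beta_i^2\,(\bar\eta_0\cdot f_i)\,f_i\neq0.
\end{equation}

For the first pairing, use the blow-up decomposition
\[
 W=H^1(S_0,\Omega^1(-L))\oplus\bigoplus_{p\text{ new}}\CC[e_p],
\]
and the dual decomposition of $W^\vee$. The automorphism $A$ is defined on $S_0$ and fixes $\Delta$ pointwise. Its lift is a nonzero scalar on $\LL|_\Delta$. So $A$ preserves the decomposition and acts on the second summand by a nonzero scalar.

By (b) and \eqref{cur:square}, the second component of $(R_i-1)^2\eta_0$ is a nonzero multiple of $\sum[e_p]$, summed over the four new points of the $i$th block. The same holds for $\eta_0^\vee$. These sets of four points are disjoint. Hence the $k\times k$ matrix
\[
 \bigl\langle(R_i-1)^2\eta_0^\vee,\ A(R_j-1)^2\eta_0\bigr\rangle
\]
is an invertible diagonal matrix plus a matrix of rank less than $k$. It is therefore nonzero. Its entries are linear combinations of values of the first pairing.
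\end{proof}

\begin{proposition}\label{cur:resonance}
Fix such $u,u'$. For large $n$ there is $\lambda_n\in\CC^*$, with $\sup|\lambda_n\Phi_n|\to0$, such that the threefold $V$ associated with $(g_n,\lambda_n)$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $H^i(V,\Theta)_l=0$ for all $i$ and all $l\geq2$.
\item $H^i(V,\Theta)_1$ has dimension one for $i=1,2$ and vanishes otherwise.
\item The image in $W$ of a generator of $H^1(V,\Theta)_1$ has nonzero integral over every $\Gamma_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\pi:H^1(S,\cT_1)\to W$ be the map given by \eqref{cur:atiyah}. It commutes with $\cG$ and $A$, and with $\sigma$ up to a root of unity. Lift $\eta$ to a $\theta$-eigenvector $\tilde\eta\in H^1(S,\cT_1)$. The operators $\theta^{-n}u^{\pm n}$ converge to the projections onto their dominant eigenlines. Hence
\[
 \theta^{-2n}u^nRu^{-n}\longrightarrow c\,\tilde\eta\,\langle\eta^\vee,\pi(\cdot)\rangle.
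\]
By (a), $c$ is a nonzero multiple of $\bar\eta_-\cdot R\bar\eta_-$, where $\bar\eta_-$ is the $\theta^{-1}$-eigenvector. By \eqref{con:eichler}, this number is $-\frac12\beta^2(\bar\eta_-\cdot f)^2\neq0$. The same applies to $u'$ and $R'$.

Thus $\theta^{-4n}\Phi_n^*$ converges on $H^1(S,\cT_1)$ to an operator of rank one with image $\CC\tilde\eta'$. Its trace is nonzero by Lemma~\ref{cur:nonzero}. For large $n$, therefore, $\Phi_n^*$ has a simple eigenvalue of modulus comparable to $\theta^{4n}$, whose eigenline tends to $\CC\tilde\eta'$. Let $\lambda_n$ be the inverse of this eigenvalue. By Lemma~\ref{cur:unipotent}(ii), $\sup|\Phi_n|\leq e^{o(n)}$, so $\sup|\lambda_n\Phi_n|\to0$.

The exceptional curves over the three points of $\Gamma_i$ are fixed by $u'$, so they are orthogonal to $\bar\eta'$. By (b), the integral of $\eta'$ over $\Gamma_i$ is $h\cdot\bar\eta'$. This is nonzero, since $h^2>0$ and $\bar\eta'$ is isotropic. So (iii) holds for large $n$.

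It remains to show that $1-\Psi^*$ is invertible on $H^i(S,\cT_l)$ for $(i,l)\neq(1,1)$. For fixed $l$, the norm of $\Psi^*$ is at most $|\lambda_n|^l\theta^{4n}e^{o(n)}$ if $i=1$, and at most $|\lambda_n|^le^{o(n)}$ otherwise. These bounds tend to zero unless $(i,l)=(1,1)$.

For large $l$ we need a uniform bound. We have $\cT_l=\cT_1\otimes\LL^{1-l}$, and $\Phi_n^*$ on $\cT_1$ is a composite of $O(n)$ maps from a fixed finite set. So on Dolbeault forms with the supremum norm,
\[
 \|\Psi^*\|\leq|\lambda_n|^l\,K^n\,(\sup|\Phi_n|)^{l-1},
\]
with $K$ independent of $n$ and $l$. This also bounds the eigenvalues on cohomology. For large $n$ it is at most $\theta^{-3nl}K^n$, which is less than one once $\theta^{3l}>K$. Lemma~\ref{cur:sequence} now gives (i) and (ii).
\end{proof}

\subsection{The deformation}

Use $s_L$ to write $\LL^\times|_{\Gamma_i}=\Gamma_i\times\CC^*$. Choose distinct numbers $t_i\in\CC^*$. The curves $\Gamma_i\times\{t_i\}$ are pairwise disjoint, and their normal bundles are $\cO\oplus\cO(-2)$. Fix $n$ so large that Proposition~\ref{cur:resonance} applies and these curves lie in the interior of a collar \eqref{con:collar}. Proposition~\ref{lat:choice}(v) puts $V$ in a holomorphic family $V_{\varepsilon,\lambda}$ with a circle action, with parameters near $(0,\lambda_n)$.

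\begin{proposition}\label{cur:curves}
There are $(\varepsilon,\lambda)$ near $(0,\lambda_n)$ and a small integrable $\varphi\in A^{0,1}(V_{\varepsilon,\lambda},\Theta)$ such that the resulting complex structure has a $(-1,-1)$-curve close to each $\Gamma_i\times\{t_i\}$.
\end{proposition}

\begin{proof}
The weight-one cohomology of the family is computed by the cone of $1-\Psi^*$ on the derived direct image of $\cT_1$. By Grauert's theorem \cite[Ch.~III]{BS}, this is locally a finite complex of free modules, which we may take minimal at $(0,\lambda_n)$. By Proposition~\ref{cur:resonance}(ii) it has the form $\cO\xrightarrow{m}\cO$, in degrees one and two. The function $m(0,\cdot)$ is not identically zero, since $\Phi_n^*$ has finitely many eigenvalues. So for any direction $\varepsilon'$, Puiseux's theorem gives a holomorphic arc
\[
 \tau\longmapsto(s\varepsilon',\lambda(\tau)),\qquad s=\tau^e,\quad\lambda(0)=\lambda_n,
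\]
on which $m=0$. Along this arc, $H^1(\Theta)_1$ has constant dimension one.

Choose invariant Hermitian metrics depending smoothly on $\tau$. There is then a nonzero harmonic form $\varphi_1(\tau)$ of weight one depending smoothly on $\tau$ \cite[Ch.~7]{Kodaira}. On the closed span of the weights $l\geq2$, the Laplacian is invertible at $\tau=0$ by Proposition~\ref{cur:resonance}(i). It therefore has an inverse $\mathbf G_\tau$ there for small $\tau$.

The sheaf $\Theta$ is closed under brackets, and the bracket of two forms of positive weight has weights at least two. The implicit function theorem solves
\[
 \varphi=s\varphi_1(\tau)+\tfrac12\bar\partial^*\mathbf G_\tau[\varphi,\varphi]
\]
among forms of positive weight. The solution is smooth, and $\varphi=s\varphi_1(\tau)+O(s^2)$ in any fixed $C^j$ norm. The harmonic part of $[\varphi,\varphi]$ is zero. By the argument of Kodaira, Nirenberg and Spencer \cite{KNS}, $\varphi$ is integrable.

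Take $\tau$ real and positive. Before deformation by $\varphi$, the collar is an open subset of $\LL^\times$ and does not depend on $\lambda$. On the collar we thus have complex structures $J_s=J_0+s\dot J+o(s)$. The class of $\dot J$ is the Kodaira--Spencer class of $\varepsilon'$, which has weight zero, plus $[\varphi_1(0)]$.

Its image in $H^1$ of the normal bundle of $\Gamma_i\times\{t\}$ lies in $H^1(\Gamma_i,N_{\Gamma_i/S})\simeq\CC$ and equals
\[
 o_i(t)=c_i\varepsilon_i'+\kappa_it.
\]
Here $c_i\neq0$, because a line can follow three points to first order only if they stay collinear to first order. Contraction with $\omega$ identifies $T_S\to N_{\Gamma_i/S}$ with $\Omega^1\to K_{\Gamma_i}$. So $\kappa_i$ is the integral in Proposition~\ref{cur:resonance}(iii), and it is nonzero. Choose $\varepsilon_i'=-\kappa_it_i/c_i$. Then $o_i$ has a simple zero at $t_i$.

The curves $\Gamma_i\times\{t\}$ account for all of $H^0$ of the normal bundle. The Lyapunov--Schmidt reduction of the Cauchy--Riemann equation near $\Gamma_i\times\{t_i\}$ is therefore a single complex equation $\Xi_s(t)=0$ with $\Xi_0=0$. Moreover $\Xi_s/s\to o_i$ in $C^1$. For small $s$ this equation has a nondegenerate zero near $t_i$. The zero gives an embedded holomorphic sphere whose normal bundle has $H^1=0$. That bundle has degree $-2$, so it is $\cO(-1)^{\oplus2}$.
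\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:theorem}]
Apply Proposition~\ref{con:log} to the pair $(V_{\varepsilon,\lambda},\varphi)$ of Proposition~\ref{cur:curves}. This gives a compact complex threefold $X$ containing the $(-1,-1)$-curves. They are disjoint because they are close to disjoint curves.

The smooth manifold $X$ is the one attached to the admissible data at $(\varepsilon,\lambda)$, and the small form $\varphi$ does not change $c_1$. Propositions~\ref{lat:choice} and~\ref{hom:main} give simple connectivity, $c_1=0$, the isomorphism $H_2(X)\simeq\Lambda$, and the classes $\alpha_i$. They also show that the rational cup form and $p_1$ depend only on $r$ and $\gamma$. Finally $\chi(X)=2+2r-2\gamma$, so $b_3(X)=2\gamma$.
\end{proof}

\section{Topological type}\label{top:section}

Let $\Lambda$ be a finitely generated abelian group, and put $\Omega=\Omega_6^{\mathrm{Spin}}(K(\Lambda,2))$. A closed oriented simply connected spin six-manifold $M$ with a homomorphism $H_2(M)\to\Lambda$ has a class $[M]\in\Omega$. For $\alpha\in\Lambda$, let $[\PP^3,\alpha]$ be the class given by sending a line to $\alpha$. Complex conjugation shows that $[\PP^3,-\alpha]=-[\PP^3,\alpha]$.

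We use the classification of Zhubr \cite{Zhubr}, which is also a case of Kreck's theorem \cite[Theorem~D]{Kreck}. \emph{Two such manifolds, equipped with isomorphisms $H_2\simeq\Lambda$, are orientation-preservingly diffeomorphic if they have the same Euler characteristic and the same class in $\Omega$.} The next lemma is proved in Appendix~\ref{app:bordism}.

\begin{lemma}\label{top:generate}
Every class $[M]$ is a sum of classes $[\PP^3,\alpha]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{intro:main}]
Consider the flop $X^+$ of a complex threefold $X$ along a $(-1,-1)$-curve of class $\alpha$. It replaces $(S^3\times D^4)/S^1$ by $(D^4\times S^3)/S^1$, where the circle has weights $(1,1,-1,-1)$. The curves have real codimension four. So the flop preserves $\pi_1$, $H_2$ and the vanishing of $c_1$, and it clearly preserves the Euler characteristic. The union of the two pieces is $S^7/S^1\cong\PP^3$. Hence $[X]-[X^+]=\pm[\PP^3,\alpha]$, with a universal sign.

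Now let $M$ be given, with $H_2(M)\simeq\Lambda=G\oplus\Z^r$ and $b_3(M)=2\gamma$. The group $\Omega$ is finitely generated. Rationally it is $H_6\oplus H_2$ of $K(\Lambda,2)$, detected by the cup form and $p_1$. So only finitely many classes in $\Omega$ have the invariants $\mu,\wp$ of Theorem~\ref{main:theorem}.

For each such class $\xi$ that is represented by a simply connected manifold, use Lemma~\ref{top:generate} to write $\xi-[M]$ as a sum of terms $\pm[\PP^3,\alpha]$, with the universal sign. Let $(\alpha_i)$ be the concatenation of these finitely many lists, and let $X$ be the threefold given by Theorem~\ref{main:theorem}. Its class is one of the $\xi$. Flop the curves in the corresponding sublist. The result is a simply connected complex threefold with $c_1=0$, with $H_2\simeq\Lambda$, and with the Euler characteristic and bordism class of $M$. By the classification, it is diffeomorphic to $M$ by an orientation-preserving map.
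\end{proof}

\begin{proof}[Proof of Corollary~\ref{intro:cor}]
Here $H^2(M;\Z)=0$. An almost complex structure therefore has $c_1=0$, which forces $M$ to be spin. Theorem~\ref{intro:main} gives the converse, for either orientation.

The only nonzero homotopy group of $SO(6)/U(3)=\PP^3$ in degrees at most six is $\pi_2=\Z$. So any two almost complex structures inducing the same orientation on $M$ are homotopic. The last assertion follows from Theorem~\ref{main:theorem} with $r=\gamma=0$ and Poincar\'e duality.
\end{proof}

\appendix
\section{The rational surfaces}\label{app:surface}

\begin{proof}[Proof of Lemma~\ref{con:block}]
An automorphism fixing $\Delta$ pointwise lifts to the blow-up of any finite subscheme of the smooth locus of $\Delta$. So we may discard all points not named in the block.

Suppose first that the block is a sum block with $I\neq\emptyset$. Consider the pencil of lines through $o$. By independence, the line through $o$ and $p\in I$ is transverse to $\Delta$ and contains no other named point. On the minimal resolution, its fiber is a chain with self-intersections $(-1,-2,\dots,-2,-1)$, and $\Delta$ meets the two ends. Contract this chain starting from the line instead of from $e_p$, and contract the nine exceptional curves.

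We obtain a Hirzebruch surface with an irreducible anticanonical curve, so its index is at most two. The image of $e_o$ is a section of square $2d-1$, so the index is one. Its negative section has class $h_I-h+e_o$. By independence, the period of this class is not one of the nine points, so the section avoids them. Contracting it gives a plane in which $h_I$ is the class of a line. Every contraction used is the inverse of a blow-up at a smooth point of $\Delta$.

In all cases it now suffices to construct $T$ on the blow-up of a plane at the nine points. Since $\per(f)=0$, the system $|f|$ is an elliptic pencil with fiber $\Delta$. A component of a reducible fiber would be a root of period zero. Modulo $f$, the roots are $e_p-e_{p'}$ and $\pm(h_I-e_p-e_{p'}-e_{p''})$, with $h_I=h$ for a copy block. Their periods are nonzero by independence. Thus all fibers are irreducible.

The Mordell--Weil group is then $f^\perp/\Z f$, and the translations by $\pm\beta$ act by \eqref{con:eichler} and its inverse \cite{Shioda}. They preserve $\omega$ and the pencil, so they act trivially on $\cO(\Delta)|_\Delta$. On $\Delta$ they add $\pm\per(\beta)=0$. We used independence only through finitely many inequalities, so the construction persists holomorphically under small changes.

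Finally, suppose that the pencil of a copy block has no nodal fiber. Its $j$-function then has no poles and vanishes at $\Delta$, so it is identically zero. The surface has an automorphism preserving the fibers and acting on $\Pic^0\Delta=\CC$ by $\delta$. Hence $\per(f^\perp)$ is stable under multiplication by $\delta$. This group contains $x-x'$. But $\delta(x-x')$ is not an integral combination of the nine points, which is a contradiction.
\end{proof}

\begin{lemma}\label{app:genus}
Suppose that $S$ is smooth. Let $|f|$ and $|f'|$ be pullbacks, under products of transvections, of the pencils of two copy blocks, with $f\cdot f'=4$. Put $k=\lfloor\gamma/2\rfloor$. Then $|f+kf'|$ contains an irreducible curve of geometric genus $\gamma$ that has at worst nodes and avoids $\Delta$.
\end{lemma}

\begin{proof}
Take $F\in|f|$ nodal if $\gamma$ is even and smooth if $\gamma$ is odd. If $k=0$, we are done. Otherwise, let $C$ be the union of $F$ and $k$ general members $F_i$ of $|f'|$. Mark two of the four nodes $F\cap F_i$ for each $i$. Let $C'$ be the normalization of $C$ at all unmarked nodes. It is connected and has arithmetic genus $\gamma$.

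Since $C$ avoids $\Delta$ and $H^1(\cO_S)=0$, the tangent space to $|C|$ at $C$ is $H^0(\omega_C)$. The sections vanishing at the unmarked nodes form $H^0(\omega_{C'})$. As $C'$ is connected, the codimension of this subspace is the number of unmarked nodes. So the curves retaining those nodes form a smooth family with tangent space $H^0(\omega_{C'})$. No marked node disconnects $C'$. A general section of $\omega_{C'}$ therefore has nonzero residue at every marked node, and a general curve of the family smooths all of them. That curve has the required properties.
\end{proof}

\section{Proof of the bordism lemma}\label{app:bordism}

\begin{proof}[Proof of Lemma~\ref{top:generate}]
We first reduce to the case of free $\Lambda$. The map $M\to K(\Lambda,2)$ is given by integral classes and by classes $x_i\in H^2(M;\Z/m_i)$. The integral Bocksteins of the $x_i$ are torsion. By the Hurewicz theorem and the Whitney trick, their Poincar\'e duals are represented by disjoint embedded three-spheres. These have trivial normal bundles, since $\pi_2(SO(3))=0$.

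Surgery on these spheres is a spin bordism over $K(\Lambda,2)$. The Bocksteins vanish on the complement of the spheres. They also vanish on the new manifold, because $H^3(D^4\times S^2,S^3\times S^2)=0$. So the $x_i$ lift to integral classes there, and $[M]$ comes from $\Omega_6^{\mathrm{Spin}}(K(\Z^s,2))$ for some $s$.

By surgery below the middle dimension, each element of the latter group is represented by a simply connected manifold with $H_2\simeq\Z^s$. Its homology is torsion-free. By Wall's theorem \cite{Wall}, it is determined up to summands $S^3\times S^3$ by its cup form $(\mu_{ijk})$ and its Pontryagin numbers $(p_i)$, which satisfy
\[
 \mu_{iij}\equiv\mu_{ijj}\pmod2,\qquad p_i\equiv4\mu_{iii}\pmod{24}.
\]
So these invariants determine the bordism class. For $[\PP^3,\alpha]$ they are $\alpha^{\otimes3}$ and $4\alpha$.

Let $(b_i)$ be the standard basis of $\Z^s$. Subtracting multiples of the classes for $\alpha=b_i+b_j+b_k$ kills the $\mu_{ijk}$ with distinct indices. By the first congruence, the classes for $b_i\pm b_j$ then kill the $\mu_{iij}$. The classes for $b_i$ kill the $\mu_{iii}$. What remains has $\mu=0$ and $24\mid p_i$. It is a combination of the classes $[\PP^3,2b_i]-8[\PP^3,b_i]$, whose invariants are $\mu=0$ and $p=-24b_i$. Negative coefficients are absorbed by replacing $\alpha$ with $-\alpha$.
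\end{proof}

\end{document}
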